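\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\Upsilon}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\pv}{par}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\relint}{relint}

\begin{document}
\small

\title{\bf Wet parts and Sylvester's problem for\\ symmetric convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize
Let $P_N$ be the convex hull of $N$ independent uniform points in a centrally symmetric convex body $K\subset\R^n$ of volume one. We prove that, for $N\gr N_0(n)$, the expected volume of $P_N$ is maximal if and only if $K$ is a parallelotope. We also prove that parallelotopes are the only symmetric bodies that minimize the volume of the wet part at any given level $t\ls t_0(n)$. The leading asymptotic terms do not decide these questions, because they are the same for the cube, the cross-polytope and all other Hanner polytopes. The proof combines a complex analytic inequality for the second term, a two-term lower semicontinuity theorem for wet parts, and an exact comparison near the cube.
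\end{abstract}

\section{Introduction}\label{sec:intro}

Let $K$ be a convex body in $\R^n$, $n\gr2$, and let $P_N$ be the convex hull of $N$ independent points chosen uniformly from $K$. We consider the affine invariant
$$V_N(K)=\E|P_N|/|K|.$$
Its deterministic counterpart is the relative volume $w_K(t)$ of the wet part, the union of all caps of $K$ of relative volume at most $t$. B\'ar\'any and Larman \cite{BL} proved that $1-V_N(K)$ has the order of $w_K(1/N)$, and that $w_K(t)$ is always at least of order $t\log^{n-1}(1/t)$. The doubling theorem of Giannopoulos and Pafis \cite{GP} and the work of Pafis \cite{Pafis} extend the first of these results to all log-concave measures. These theorems determine orders of magnitude. An older question, which goes back to Sylvester's four point problem, asks for the exact extremal bodies.

The minimum of $V_N$ is attained at ellipsoids, by a theorem of Groemer \cite{Groemer}. In the plane the maximum is attained exactly at triangles; see Blaschke \cite{Blaschke}, Dalla and Larman \cite{DL} and Giannopoulos \cite{G92}. The problem of the maximum among centrally symmetric bodies was studied by Meckes \cite{Meckes}, who showed that parallelograms are maximizers in the plane. Uniqueness is due to Saroglou \cite{Saroglou}. For $n\gr3$ the cube and the cross-polytope are both natural candidates, and to our knowledge the symmetric maximizer has not been identified for any $N>n$. The second moment version for $N=n+1$ is the problem of maximizing the isotropic constant. It was recently solved among all convex bodies \cite{OAI-iso}, and as far as we know it is open among symmetric ones.

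For a fixed polytope $P$, B\'ar\'any and Buchta \cite{BB} and Sch\"utt \cite{Schutt} proved that
\begin{equation}\label{eq:BB}
1-V_N(P)\sim\frac{\Phi(P)}{(n+1)^{n-1}(n-1)!}\,\frac{\log^{n-1}N}{N},\qquad
w_P(t)\sim\frac{\Phi(P)}{n!\,n^{n-1}}\,t\log^{n-1}\frac1t,
\end{equation}
where $\Phi(P)$ is the number of flags $F_0\subset\dots\subset F_{n-1}$ of faces of $P$. In the symmetric class, \eqref{eq:BB} does not single out a candidate. The cube, the cross-polytope and every other Hanner polytope have $2^nn!$ flags, the value which is minimal according to Kalai's flag conjecture (see \cite{FVW}).

We solve the symmetric problem in each dimension for all but finitely many $N$. Write $Q=[0,1]^n$, let $\pv(K)$ be the least volume of a parallelotope containing $K$, and set
$$\df(K)=1-|K|/\pv(K).$$

\begin{theorem}\label{th:random}
For every $n\gr2$ there exists $N_0(n)$ such that, for every centrally symmetric convex body $K\subset\R^n$ and every $N\gr N_0(n)$,
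$$V_N(K)\ls V_N(Q)-\frac{\df(K)}{N}.$$
In particular, parallelotopes are the only maximizers of $V_N$ among centrally symmetric convex bodies.
\end{theorem}

By Efron's identity \cite{Efron}, $\E f_0(P_{N+1})=(N+1)(1-V_N(K))$. Hence parallelotopes are also the only minimizers of the expected number of vertices. The theorem is deduced from a sharp form of the B\'ar\'any--Larman lower bound.

\begin{theorem}\label{th:wet}
For every $n\gr2$ there exists $t_0(n)>0$ such that, for every centrally symmetric convex body $K\subset\R^n$ and every $0<t\ls t_0(n)$,
$$w_K(t)\gr w_Q(t)+t\df(K).$$
The same inequality holds if the wet part is defined by zonoid depth instead of half-space depth.
\end{theorem}

The thresholds do not depend on $K$. They come from a compactness argument and are not explicit. Small values of $N$, including the classical case $N=n+1$, are not covered.

The tie between the Hanner polytopes is broken by the second term of the expansions in \eqref{eq:BB}. It is controlled by a number $\fs(P)$, defined in Section~\ref{sec:flags}, for which we prove the following inequality.

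\begin{theorem}\label{th:flags}
Let $P\subset\R^n$ be a centrally symmetric polytope. Then $\Phi(P)\gr2^nn!$. If equality holds, then $\fs(P)\gr\log\pv(P)$.
\end{theorem}

The proof uses a conformal map with prescribed real part on the boundary, together with a lower bound for a Monge--Amp\`ere mass. This idea is taken from the proof of the symmetric Mahler conjecture in \cite{OAI-Mahler}. The first assertion is Kalai's flag inequality. It comes out of that method by a change of the conformal map, and we claim no priority for it. The second assertion is the additional information that we need. A two-term expansion of a similar kind, for volumes in Funk geometry, was obtained by Faifman, Vernicos and Walsh \cite{FVW}.

An extremal body may depend on $t$ and may have structure at all scales down to $t$, so expansions for fixed polytopes are not enough. We show that the first two terms are lower semicontinuous when the body and the level vary simultaneously. Together with Theorem~\ref{th:flags}, this forces extremal bodies to converge to a parallelotope. A rigidity argument improves the convergence to the rate $t^{1-o(1)}$. At that distance we compare $K$ with a circumscribed cube directly, and show that the floating body loses more volume than the body does.

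\medskip

Section~\ref{sec:prelim} collects the basic estimates for depth. Theorem~\ref{th:flags} is proved in Section~\ref{sec:flags}. Sections~\ref{sec:lsc}, \ref{sec:rigid} and \ref{sec:cube} contain the semicontinuity theorem, the rigidity argument and the comparison near the cube. Theorems~\ref{th:wet} and~\ref{th:random} are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Volume in the appropriate dimension is denoted by $|\cdot|$, and Hausdorff distance by $d_H$. The constants $c,C$ and those implicit in $\lesssim$ and $\approx$ depend only on the dimension. In Sections~\ref{sec:flags}--\ref{sec:rigid} they may also depend on a fixed polytope and other fixed data, but not on the index $j$ of a sequence. We often omit this index. Convergence to an unbounded convex set is understood locally. We always write $R=\log(1/t)$. For $k\gr1$ set
$$\U_k(r)=\frac{r^{k-1}}{k!\,(k-1)!}\quad(r>0),\qquad \U_k(r)=0\quad(r\ls0).$$
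For $k\gr2$ and $\beta\in\R$,
\begin{equation}\label{eq:int}
\int_0^{\eta}\U_{k-1}(k\log s+\beta)\,\frac{ds}s=\U_k(k\log\eta+\beta).
\end{equation}

\subsection{Two depth functions}

Fix $\alpha\in\{0,1\}$, and interpret $\ell_+^0$ as the indicator of $\{\ell>0\}$. For a closed convex set $K\subset\R^n$ define
$$D_K(x)=\inf\Big\{\int_K\ell_+^\alpha:\ \ell\text{ affine},\ \ell(x)=1\Big\},\qquad W_K(t)=|\{x\in K:D_K(x)\ls t\}|,$$
and, for a convex body, $w_K(t)=W_K(t|K|)/|K|$. For $\alpha=0$ the function $D_K/|K|$ is Tukey's half-space depth, and $w_K$ is as in the introduction. For $\alpha=1$ it is the zonoid depth of Koshevoy and Mosler \cite{KM}. We treat the two cases together.

The function $D_K$ increases with $K$ and vanishes outside the interior of $K$. For invertible affine $A$ we have $D_{AK}(Ax)=|\det A|D_K(x)$. The sets $\{D_K>t\}$ are convex, because an affine function equal to $1$ at a point of a segment is at least $1$ at an endpoint. If $M\subseteq K$ is symmetric about $x$, then $D_K(x)\gr|M|/2$.

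Let $B$ be a product of factors $[0,1]$ and $[0,\infty)$. For $x\in B$, let $\bar x_i$ be the distance from $x_i$ to the nearest endpoint of its factor, and put $\Pi(x)=\prod_i\bar x_i$. We use this notation on the facets of $Q$ as well. Set
$$\kappa=D_{[0,\infty)^n}(1,\dots,1),\qquad \vartheta(u)=\kappa^{-1}D_{[0,1]\times[0,\infty)^{n-1}}(u,1,\dots,1).$$

\begin{lemma}\label{lem:box}
Let $x$ be an interior point of $B$. Then $D_B(x)\approx\Pi(x)$. If $\ell(x)=1$ and $\int_B\ell_+^\alpha\ls2D_B(x)$, then $|z_i-x_i|\lesssim\bar x_i$ for all $i$ and all $z\in B\cap\{\ell>0\}$. Consequently there is $s_0>0$ such that, if $x_i\ls s_0$, replacing the $i$-th factor $[0,1]$ by $[0,\infty)$ does not change $D_B(x)$.
\end{lemma}

\begin{proof}
The set $B$ contains $M=\prod[x_i-\bar x_i,x_i+\bar x_i]$ and lies in an orthant whose facets have distances $\bar x_i$ from $x$. This gives the first claim. Let $M^+=M\cap\{\ell\gr1\}$. If $z\in B$ and $\ell(z)>0$, then $\ell\gr1/2$ on $\frac12M^++\frac12[x,z]$. This set contains at least $c|z_i-x_i|/\bar x_i$ disjoint translates of $\frac12M^+$, which gives the second claim. If $x_i$ is small, then $B\cap\{\ell>0\}$ does not reach $z_i=1$. By convexity it does not grow when the factor is enlarged.
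\end{proof}

Thus $\vartheta(u)=\vartheta(1-u)\approx\min\{u,1-u\}$, and $\vartheta(u)=u$ for $u\ls s_0$. We also use $\vartheta_0(u)=u(1-u)$. For $\theta\in\{\vartheta,\vartheta_0\}$ put
$$\fc(\theta)=\lim_{\eta\to0}\Big(\log\eta+\int_\eta^{1/2}\frac{du}{\theta(u)}\Big).$$
Note that $\fc(\vartheta_0)=0$.

\begin{lemma}\label{lem:cube}
As $t\to0$, we have $W_Q(\kappa t)=2^nn!\,t\,\U_n\big(R+1+n\fc(\vartheta)+o(1)\big)$.
\end{lemma}

\begin{proof}
On $[0,s_0]^n$ we have $D_Q=\kappa\Pi$, so each of the $2^n$ corners contributes $t\sum_{i<n}\log^i(s_0^n/t)/i!$. On $[s_0,1-s_0]\times[0,s_0]^{n-1}$ we have $D_Q=\kappa\vartheta(x_1)x_2\cdots x_n$, so each of the $n2^{n-1}$ edges contributes
$$(1+o(1))\frac{tR^{n-2}}{(n-2)!}\int_{s_0}^{1-s_0}\frac{du}{\vartheta(u)}.$$
On the remaining set at least two $\bar x_i$ exceed $s_0$, and it contributes $o(tR^{n-2})$. Adding these terms gives the result.
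\end{proof}

\subsection{Circumscribed cones}

For a convex body $K$ of dimension $k$ and $x\in K$ define
$$\pi_K(x)=\inf\frac{\ell_1(x)\cdots\ell_k(x)}{|\det(\nabla\ell_1,\dots,\nabla\ell_k)|},\qquad U_K(t)=|\{x\in K:\pi_K(x)\ls t\}|,$$
where the $\ell_i$ are affine and non-negative on $K$. Since $K$ lies in the simplicial cone $\{\ell_i\gr0\}$, we have $D_K\ls\kappa\pi_K$ when $k=n$.

By the separation theorem, a non-negative affine function on a section through an interior point of $K$ extends to a non-negative affine function on $K$. Suppose that $h_1,\dots,h_m\gr0$ on $K$ are affine with orthonormal gradients, and let $S$ be the section through $x\in\operatorname{int}K$ on which they are constant. Then
\begin{equation}\label{eq:section}
\pi_K(x)\ls h_1(x)\cdots h_m(x)\,\pi_S(x).
\end{equation}
The next lemma follows the induction on sections used in \cite{BL}, keeping track of the leading constant.

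\begin{lemma}\label{lem:cap}
Let $K$ be a convex body of dimension $k$. Every cap of $K$ of volume $V$ meets $\{\pi_K\ls t\}$ in a set of volume at least $k!\,t\,\U_k(\log(cV/t))$. Moreover, $U_K(t)\gr(k+1)!\,t\,\U_k(\log(c|K|/t))$.
\end{lemma}

\begin{proof}
The case $k=1$ is clear. Every convex body has $k+1$ exposed points, hence $k+1$ disjoint caps, and these persist under small perturbations. By compactness modulo affine maps, they may be chosen of volume at least $c|K|$. So the first claim implies the second in the same dimension.

Let the cap be $K\cap\{h\ls\eta\}$, where $|\nabla h|=1$ and $0=\min_Kh<\eta\ls\max_Kh$. One of its sections $\{h=s\}$ has volume at least $V/\eta$. By convexity, $|K\cap\{h=s\}|\gr(s/\eta)^{k-1}V/\eta$ for $s\ls\eta/2$. Apply the second claim to these sections at level $t/s$, and use \eqref{eq:section} and \eqref{eq:int}.
\end{proof}

\section{Flags of symmetric polytopes}\label{sec:flags}

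\subsection{The second coefficient}

Let $P$ be a polytope of dimension $k\gr1$. For every proper non-empty face $G$, fix an affine function $h_G$ with unit gradient which is non-negative on $P$ and vanishes there exactly on $G$. For a vertex $v$, let $L_v$ be the section of the tangent cone at $v$ by $\{h_v=1\}$. It is a polytope of dimension $k-1$, and it inherits such functions by restriction and normalization.

Let $\cF=(F_0,\dots,F_{k-1})$ be a flag with $F_0=\{v\}$ and $F_1=[v,v']$, where $F_k=P$. It induces a flag $\cF'$ of $L_v$. A point has one flag, with value $0$, and we define recursively
$$\fs_\cF=k\log h_v(v')+\fs_{\cF'},\qquad \fs(P)=\frac1{\Phi(P)}\sum_\cF\fs_\cF.$$
All our statements hold for every choice of the functions $h_G$. Let $\Phi(e)$ be the number of flags containing a given edge $e$ and a given endpoint of it. Then $\Phi(L_v)=\sum_{e\ni v}\Phi(e)$ and
\begin{equation}\label{eq:rec}
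\Phi(P)\fs(P)=\sum_v\Big(\Phi(L_v)\fs(L_v)+k\sum_{e=[v,v']}\Phi(e)\log h_v(v')\Big).
\end{equation}
For a segment, $\fs$ is the logarithm of its length.

If $I$ is a family of $k$ non-negative affine functions on $P$ with independent gradients, let $\pi_I$ be their product divided by the absolute value of the determinant of their gradients. We write $\pi_\cF$ when $I=(h_{F_0},\dots,h_{F_{k-1}})$. For $x\in\operatorname{int}P$ put $\Omega(x)=k!\,|(P-x)^\circ|$. The simplex with vertices $0$ and $-\nabla\ell/\ell(x)$, $\ell\in I$, lies in $(P-x)^\circ$ and has volume $1/(k!\,\pi_I(x))$. The simplices of the flags form a barycentric subdivision. Therefore
\begin{equation}\label{eq:Omega}
\frac1{\pi_I}\ls\Omega=\sum_\cF\frac1{\pi_\cF}.
\end{equation}

\begin{lemma}\label{lem:mellin}
For every flag $\cF$, as $\eps\to0^+$,
$$\int_P\pi_\cF^{\eps-1}\,dx=\frac{1+\eps\fs_\cF+o(\eps)}{k!\,\eps^k}.$$
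Under the probability measure proportional to $\pi_\cF^{\eps-1}dx$, each function $1/(\pi_I\Omega)$ converges in probability to $0$ or to $1$.
\end{lemma}

\begin{proof}
Write $x=v+s(y-v)$ with $y\in L_v$ and $0\ls s\ls r(y)$. The function $r$ is continuous and positive, and it equals $h_v(v')$ at the vertex of $L_v$ given by $F_1$. Since $\pi_\cF(x)=s^k\pi_{\cF'}(y)$ and $dx=s^{k-1}ds\,dy$,
$$\int_P\pi_\cF^{\eps-1}dx=\frac1{k\eps}\int_{L_v}r(y)^{k\eps}\,\pi_{\cF'}(y)^{\eps-1}dy.$$
Put $h_{-1}=1$ and $h_i=h_{F_i}$. Induction on $k$ shows that all ratios $h_i/h_{i-1}$ tend to $0$ in probability. In particular $y$ concentrates at the vertex given by $F_1$, and the expansion follows by induction.

Expand an affine function as $\ell=\sum_{i\gr-1}c_ih_i$. The first index $i(\ell)$ with a non-zero coefficient is the largest $i$ for which $\ell$ vanishes on $F_i$, where $F_{-1}=\varnothing$. The ratio $\pi_\cF/\pi_I$ is the absolute value of the determinant of the matrix $(c_ih_i/\ell)$, indexed by $\ell\in I$ and $0\ls i<k$. Hence it tends to $1$ if the indices $i(\ell)$ are a permutation of $0,\dots,k-1$, and to $0$ otherwise. Since $i(h_G)\ls\dim G$, with equality only for faces in $\cF$, the only flag with limit $1$ is $\cF$ itself. Thus $\pi_\cF\Omega\to1$, and the last assertion follows.
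\end{proof}

\subsection{A complex analytic inequality}

Let $P=\{x\in\R^n:|\langle b_i,x\rangle|\ls1,\ 1\ls i\ls m\}$, where the $\pm b_i$ are the distinct vertices of $P^\circ$. A \emph{signed basis} is a linearly independent set $I$ of $n$ of these vertices. We associate with it the functions $1-\langle b,x\rangle$, $b\in I$. The next lemma adapts the argument of \cite{OAI-Mahler}.

\begin{lemma}\label{lem:lens}
Let $0<\eps<1$. For almost every $x\in P$ there is a collection $\mathcal T_x$ of signed bases, generating cones with disjoint interiors, such that
$$\int_P\sum_{I\in\mathcal T_x}|\det I|\prod_{b\in I}(1-\langle b,x\rangle)^{\eps-1}\,dx\gr\Big(\frac{2^{1+\eps}}\eps\Big)^n.$$
\end{lemma}

\begin{proof}
\textbf{The conformal map.} Let $\Psi$ be the odd holomorphic function on the unit disc with
$$\operatorname{Re}\Psi(e^{i\theta})=1-2(\theta/\pi)^{1/\eps},\qquad0\ls\theta\ls\pi.$$
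The boundary data are Lipschitz, and analytic away from $\pm1$. So $\Psi$ is continuous on the closed disc, and the upper half-circle is mapped onto the graph of a function $\lambda$ on $[-1,1]$ which is analytic on $(-1,1)$. The lower half-circle is mapped onto the graph of $-\lambda(-\xi)$, which has the same endpoints. The winding number of the boundary curve is $\pm1$ between the two graphs and $0$ elsewhere. By the argument principle and the open mapping theorem, $\Psi$ is a conformal map onto
$$\mathcal D=\{\xi+i\eta:|\xi|<1,\ -\lambda(-\xi)<\eta<\lambda(\xi)\}.$$
Since the graphs have common endpoints and $\mathcal D\ne\varnothing$, the function $\lambda$ is not affine. If $\theta$ is uniform on the circle, then $\Psi(e^{i\theta})=\pm(\xi+i\lambda(\xi))$, where for each sign $\xi$ has the sub-probability density
$$\omega(\xi)=\eps\,2^{-1-\eps}(1-\xi)^{\eps-1}.$$

\textbf{The mass bound.} Extend $\langle b_i,\cdot\rangle$ complex linearly. On $\mathcal U=\{z\in\mathbb C^n:\langle b_i,z\rangle\in\mathcal D\text{ for all }i\}$ put $f_i=\Psi^{-1}(\langle b_i,z\rangle)$ and $\tau=\sum_i|f_i|^{2p}$, where $p$ is a positive integer. The function $\log\tau$ is plurisubharmonic, the sets $\{\tau\ls r\}$ are compact for $r<1$, and the only zero of $\tau$ is the origin, near which $\tau$ is comparable to $|z|^{2p}$. By the monotonicity and comparison theorems for generalized Lelong numbers \cite[Chapter III, (5.5) and Theorem 7.1]{Demailly}, the quantity
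$$\frac{n!}{(\pi r)^n}\int_{\{\tau<r\}}\det\Big(\frac{\partial^2\tau}{\partial z_a\partial\bar z_b}\Big)\,dz$$
is non-decreasing in $r$ and tends to $p^n$ as $r\to0$. So it is at least $p^n$ at $r=1$.

By the Cauchy--Binet formula, the determinant is the sum of the squared moduli of the Jacobians of $(f_i^p)_{i\in J}$, over the sets $J$ that index bases among $b_1,\dots,b_m$. The map $(f_i)_{i\in J}$ is injective. In the term of $J$ substitute $f_i=\rho_i^{1/(2p)}e^{i\theta_i}$, $i\in J$. We obtain
$$1\ls\sum_Jn!\int_{\rho_i>0,\ \sum\rho_i<1}\mathbb P\big(z_J(\rho,\theta)\in\mathcal U\big)\,d\rho,$$
where the $\theta_i$ are independent and uniform, and $z_J(\rho,\theta)$ solves $\langle b_i,z\rangle=\Psi(\rho_i^{1/(2p)}e^{i\theta_i})$ for $i\in J$. Let $p\to\infty$. By Fatou's lemma,
\begin{equation}\label{eq:mass}
1\ls\sum_J\mathbb P\big(\langle b_i,Z_J\rangle\in\overline{\mathcal D}\text{ for all }i\big),\qquad\text{where }\langle b_i,Z_J\rangle=\Psi(e^{i\theta_i})\text{ for }i\in J.
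\end{equation}

\textbf{The real parts.} Let $\mathcal T_x$ be the set of signed bases $I$ for which the solution $y$ of $\langle b,y\rangle=\lambda(\langle b,x\rangle)$, $b\in I$, belongs to the polytope
$$\{y:\langle b,y\rangle\ls\lambda(\langle b,x\rangle)\text{ for all }b=\pm b_i\}.$$
Writing $Z_J=x+iy$, we see that the right side of \eqref{eq:mass} is at most
$$\int_P\sum_{I\in\mathcal T_x}|\det I|\prod_{b\in I}\omega(\langle b,x\rangle)\,dx.$$

It remains to show that, for almost every $x$, no further constraint is active at such a solution $y$. The cones are then normal cones at distinct vertices, and so have disjoint interiors. The constraints of $b$ and $-b$ are not both active for almost every $x$. Any other vertex of $P^\circ$ is a combination of the vectors in $I$ with at least two non-zero coefficients, say $c_1,c_2$. If its constraint were active for a set of $x$ of positive measure, then $\lambda(\sum c_i\xi_i)=\sum c_i\lambda(\xi_i)$ would hold on an open set, by analyticity. Differentiation gives $\lambda'(\xi_1)=\lambda'(\xi_2)$ there. Then $\lambda$ is affine, a contradiction.
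\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:flags}$]
Every signed basis defines a parallelotope of volume $2^n/|\det I|$ containing $P$. So $|\det I|\ls2^n/\pv(P)$. The summand in Lemma~\ref{lem:lens} is $|\det I|^\eps\pi_I^{\eps-1}$, and hence
$$\frac{2^n}{\eps^n}\pv(P)^\eps\ls\int_P\Omega^{1-\eps}\sum_{I\in\mathcal T_x}w_I^{1-\eps}\,dx,\qquad w_I=\frac1{\pi_I\Omega}\in(0,1].$$
The simplices in $(P-x)^\circ$ associated with $I\in\mathcal T_x$ have disjoint interiors, so $\sum_{I\in\mathcal T_x}w_I\ls1$. For $\eps\ls1/4$ we have $w^{1-\eps}\ls w+C\eps\sqrt{w(1-w)}$ on $[0,1]$. Also $\Omega^{1-\eps}\ls\sum_\cF\pi_\cF^{\eps-1}$ by \eqref{eq:Omega}. There are finitely many signed bases, so both parts of Lemma~\ref{lem:mellin} give
$$2^nn!\,\pv(P)^\eps\ls\Phi(P)\big(1+\eps\fs(P)+o(\eps)\big).$$
The two assertions follow on letting $\eps\to0$.
\end{proof}

\section{Lower semicontinuity of the wet part}\label{sec:lsc}

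In the following theorem there is no relation between the two rates of convergence.

\begin{theorem}\label{th:lsc}
Let the convex bodies $K_j$ converge to an $n$-dimensional polytope $P$, and let $t=t_j\to0$. Then
$$W_{K_j}(\kappa t)\gr\Phi(P)\,t\,\U_n\big(R+1+n\fc(\vartheta)+\fs(P)-o(1)\big).$$
\end{theorem}

The main step is an estimate at one vertex. Let $T\subset\R^k$ be a pointed $k$-dimensional polyhedral cone with apex $0$. Let $h$ be linear, with unit gradient and positive on $T\setminus\{0\}$, and put $L=T\cap\{h=1\}$.

\begin{proposition}\label{prop:vertex}
Let the convex bodies $K_j$ converge to a convex set that coincides with $T$ in $\{h\ls\eta_0\}$. Let $0<\eta<\eta_0$ and $t=t_j\to0$. Then
\begin{equation}\label{eq:vertex}
X_j:=|\{x\in K_j:h(x)\ls\eta,\ \pi_{K_j}(x)\ls t\}|\gr\Phi(L)\,t\,\U_k\big(R+k\log\eta+1+\fs(L)-o(1)\big).
\end{equation}
Suppose in addition that $k\gr2$, $0\in K_j\subset\{h\gr0\}$ and $X_j\ls(1+o(1))\Phi(L)\,t\,\U_k(R)$. Then, for every $\beta<1/k$, the sets
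$$L_j(s)=s^{-1}(K_j\cap\{h=s\})$$
converge to $L$ uniformly for $t^\beta\ls s\ls\eta$.
\end{proposition}

In proving \eqref{eq:vertex} we may also assume that $0\in K_j\subset\{h\gr0\}$. This is achieved by translations tending to zero, at the cost of an arbitrarily small decrease of $\eta$. The case $k=1$ is trivial. The proof is by induction on $k$, and we first explain how the vertex estimates are assembled.

\subsection{Edges}

We consider bodies $L_j$ converging to a polytope $L$ of dimension $d\gr2$, functions $\phi_j$ on $L_j$, and a profile $\theta$, in one of two situations.
\begin{enumerate}
\item[(a)] $d=n$, $\phi_j=D_{L_j}/\kappa$ and $\theta=\vartheta$.
\item[(b)] $L$ is the base of a cone $T$ as above. The bodies $K_j\subset\{h\gr0\}$ converge to a subset of $T$, and $L_j=K_j\cap\{h=1\}$ meets the interior of $K_j$. Here $\phi_j=\pi_{K_j}$ and $\theta=\vartheta_0$.
\end{enumerate}
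In both situations $\phi_j\ls\pi_{L_j}$.

\begin{lemma}\label{lem:edge}
Let $x_j\in\relint L_j$ converge to the point with affine parameter $u\in(0,1)$ on an edge $e$ of $L$. Let $S_j$ be the section of $L_j$ through $x_j$ orthogonal to $e$. Then
$$\phi_j(x_j)\ls\big(|e|\theta(u)+o(1)\big)\,\pi_{S_j}(x_j).$$
\end{lemma}

\begin{proof}
In (a) put $K_j=L_j$, $P=L$ and $G=e$. In (b) put $P=T$, and let $G$ be the cone over $e$. Let $h_G\gr0$ be affine and vanish in $P$ exactly on $G$. Call an affine function coercive if it is at least $c(1+|z|)$ on $P$ for some $c>0$. By convexity, a coercive function is positive on $K_j$ for large $j$. Adding small multiples of such a function to $h_G$, we obtain affine functions $g_j\to h_G$ with $g_j>\max\{h_G,0\}$ on $K_j$. Put $\beta_j=g_j(x_j)^{1/2}\to0$.

Choose $\ell_1,\dots,\ell_{d-1}$ attaining $\pi_{S_j}(x_j)$, with $\ell_i(x_j)=1$, and extend them non-negatively to $K_j$. Replace $\ell_1$ by $\ell_1+\beta_jg_j/g_j(x_j)$. Its value at $x_j$ becomes $1+\beta_j$. Since the original family maximizes the determinant along $S_j$, this determinant changes by a factor $1+O(\beta_j)$. We now have
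\begin{equation}\label{eq:thin}
h_G\ls\beta_j\ell_1\quad\text{on }K_j.
\end{equation}
Let $\lambda$ be the affine parameter of $e$, extended so as to be constant in the directions of $S_j$, and linear in case (b).

In (b), for every $\zeta>0$ there is $A$ such that $\lambda+\zeta(1+h)+Ah_G$ and $h-\lambda+\zeta(1+h)+Ah_G$ are coercive. This is checked on the extreme rays of $T$. By \eqref{eq:thin}, both functions remain positive on $K_j$ when $h_G$ is replaced by $\beta_j\ell_1$. Use them together with $\ell_1,\dots,\ell_{d-1}$ in the definition of $\pi_{K_j}$. We get $\phi_j(x_j)\ls(|e|u(1-u)+O(\zeta)+o(1))\pi_{S_j}(x_j)$, as required.

In (a), the map $A_j=(\lambda,\ell_1,\dots,\ell_{n-1})$ satisfies $A_jx_j\to(u,1,\dots,1)$ and $|\det A_j|^{-1}=(1+o(1))|e|\pi_{S_j}(x_j)$. Let $\ell$ be nearly optimal in the definition of $\kappa\vartheta(u)$. Its last $n-1$ coefficients are negative, so $\ell_1$ is uniformly bounded on $K_j\cap\{\ell\circ A_j>0\}$. By \eqref{eq:thin} this set approaches $e$, so $A_j$ maps it into $[-o(1),1+o(1)]\times[0,\infty)^{n-1}$. Using a multiple of $\ell\circ A_j$ as a test function for $D_{L_j}(x_j)$ proves the claim.
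\end{proof}

\begin{lemma}\label{lem:assemble}
Suppose that \eqref{eq:vertex} holds in dimensions $d$ and $d-1$. Then, for $t=t_j\to0$,
$$|\{x\in L_j:\phi_j(x)\ls t\}|\gr\Phi(L)\,t\,\U_d\big(R+1+d\,\fc(\theta)+\fs(L)-o(1)\big).$$
\end{lemma}

\begin{proof}
Fix a small $\eta$. Since $\phi_j\ls\pi_{L_j}$, the region $\{h_v\ls\eta\}$ at a vertex $v$ contributes at least
$$\Phi(L_v)\,t\,\U_d\big(R+d\log\eta+1+\fs(L_v)-o(1)\big).$$
Let $e=[v,v']$ be an edge. The limit of the sections orthogonal to $e$ at parameter $u$ has a vertex on $e$, and $\Phi(e)$ flags contain this vertex. Apply Lemma~\ref{lem:edge} and the leading term of \eqref{eq:vertex} in these sections, and integrate with Fatou's lemma. The part of a thin tube around $e$ that lies outside the vertex regions contributes at least
$$(1-o(1))\,\Phi(e)\,t\,\U_{d-1}(R)\int_{\eta/h_v(v')}^{1-\eta/h_{v'}(v)}\frac{du}{\theta(u)}.$$
These regions are disjoint. The integral equals $\log(h_v(v')h_{v'}(v)/\eta^2)+2\fc(\theta)$, up to an error that tends to zero with $\eta$. Since $\U_{d-1}=d\,\U_d'$, the terms with $\log\eta$ cancel in the sum. We conclude by \eqref{eq:rec}, letting $\eta\to0$.
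\end{proof}

Thus Theorem~\ref{th:lsc} follows from Proposition~\ref{prop:vertex}, by situation (a).

\subsection{Vertices}

\begin{lemma}\label{lem:plane}
Inequality \eqref{eq:vertex} holds for $k=2$.
\end{lemma}

\begin{proof}
The claim is $X_j\gr t(\log(2V/t)+1-o(1))$, where $V=|T\cap\{h\ls\eta\}|$. By affine covariance we may take $T=[0,\infty)^2$, $h=x_1+x_2$ and $\eta=1$. Let $w\in\partial K_j$ tend to $(\eta_1,0)$, where $1<\eta_1<\eta_0$. After a linear change that preserves $h$ and tends to the identity, $w$ minimizes $x_2$ on $K=K_j$.

Let $\chi(y)=\min\{x_1:(x_1,y)\in K\}$ for $y\gr0$, and $\chi(y)=-y$ for $y\ls0$. This function is convex, because $0\in K\subset\{h\gr0\}$. Let $g(s)=-\min\{x_2:x\in K,\ h(x)\ls s\}$. It is concave, non-decreasing and non-negative. Define
$$Y_1=x_1-\chi(x_2),\qquad Y_2=x_2+g(Y_1).$$
Both functions are concave and non-negative on $K$; note that $Y_1=h$ where $x_2\ls0$. The map $(Y_1,Y_2)$ is a composition of two shears, so it preserves area. Using the tangent planes of $Y_1$ and $Y_2$, we get $\pi_K\ls Y_1Y_2$ almost everywhere.

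Fix $\zeta>0$ and let $Y_1,Y_2>0$ with $Y_1+Y_2<1-\zeta$. The two shears tend to the identity on this range, so the corresponding point $x$ has $h(x)<1$ for large $j$. It also belongs to $K$. If $x_2\gr0$, this is because the horizontal chord at height $x_2$ starts at $\chi(x_2)$ and reaches $\{h>1\}$. If $x_2<0$, then $x$ lies between $(Y_1,0)\in K$ and the lowest point of $K\cap\{h=Y_1\}$, which has height $-g(Y_1)$ by the choice of $w$. The part of this triangle where $Y_1Y_2\ls t$ has area $t(\log((1-\zeta)^2/t)+1+o(1))$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop:vertex}$]
Let $k\gr2$, and assume \eqref{eq:vertex} in lower dimensions. Write $\Phi=\Phi(L)$ and $r(s)=\log(s^k/t)$. We pass to subsequences freely. The sets $L_j(s)$ increase as $s$ decreases.

\smallskip
\noindent\textbf{Sections close to $L$.} For every $\zeta>0$ there is $\eps>0$ such that, for large $j$,
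\begin{equation}\label{eq:slice}
|\{x\in K_j:h(x)=s,\ \pi_{K_j}(x)\ls t\}|\gr\Phi\,\frac ts\,\U_{k-1}\big(r(s)+1+\fs(L)-\zeta\big)
\end{equation}
whenever $s\ls\eta$, $d_H(L_j(s),L)\ls\eps$ and $r(s)\gr1/\eps$. For $k=2$ this follows from \eqref{eq:section}. For $k\gr3$, consider a sequence of counterexamples with $L_j(s)\to L$ and $r(s)\to\infty$. By monotonicity of the sections, a limit of $K_j/s$ coincides with $T$ in a slab $\{1\ls h\ls1+c\}$, and hence it lies in $T$. This contradicts Lemma~\ref{lem:assemble} in situation (b).

Take $\eps$ small. Let $s_j$ be the least $s$ with $r(s)\gr R^{1/3}$ such that $d_H(L_j(s'),L)\ls\eps$ for all $s'\in[s,\eta]$. Then $s_j\to0$. For $s\gr s_j$, integrate \eqref{eq:slice} over $[s,\eta]$ using \eqref{eq:int}. This gives the right side of \eqref{eq:vertex}, with $\zeta$ in place of $o(1)$, except for a deficit
\begin{equation}\label{eq:deficit}
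(\Phi+o(1))\,t\,\U_k(r(s)).
\end{equation}
If $r(s_j)=R^{1/3}$, the deficit at $s_j$ is $o(tR^{k-1})$, and it is $o(tR^{k-2})$ when $k\gr3$. From now on suppose instead that $d_H(L_j(s_j),L)=\eps$.

\smallskip
\noindent\textbf{Changes at many scales.} For $i\gr0$ and $s=2^is_j\ls\eta/2$, put $\omega_i=d_H(L_j(s),L_j(2s))$. Choose a unit vector $\xi\perp\nabla h$ at which the support functions of these two sets differ by $\omega_i$, and let $b$ be the smaller of the two values. The cap
$$K_j\cap\{\langle\xi,x\rangle\gr b\,h(x)+\omega_is/2\}$$
lies in $\{h\ls2s\}$ and has volume at least $c\omega_i^ks^k$. By convexity $|x|\lesssim h(x)+s_j$ on $K_j$. So if $\omega_i\gr C2^{-i}$, then $h$ takes its values on this cap in $J_i=[c\omega_is,2s]$. Call $i$ active if $\omega_i\gr\max\{C2^{-i},R^{-2}\}$. Select active indices with disjoint intervals $J_i$ greedily, in decreasing order of $\omega_i$.

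Suppose that $\Phi$ indices can be selected. Omitting $J_i$ from the integral of \eqref{eq:slice} costs $O(t\,r(s)^{k-2}\log R)$. By Lemma~\ref{lem:cap}, the corresponding cap contributes $(k!-o(1))\,t\,\U_k(r(s))$, since $r(s)\gr R^{1/3}$. As $k!\gr2$, the $\Phi$ caps cover the deficit at $s_j$ and leave a surplus of at least $t\,\U_k(r(s_j))$.

\smallskip
\noindent\textbf{Changes at few scales.} Otherwise, let $S_j$ consist of $0$ and the selected indices. By the greedy rule,
$$\omega_i\ls R^{-2}+C2^{-\operatorname{dist}(i,S_j)}\quad\text{for all }i.$$
There are $O(R)$ indices, and $\sum_i\omega_i\gr\eps-o(1)$. Along a subsequence, $S_j$ splits into clusters of bounded diameter whose mutual distances tend to infinity, and the $\omega_i$ at each fixed position relative to a cluster converge. For some cluster these limits are not all zero. Take the cluster with the largest indices for which this happens, choose $i$ in it, and put $\sigma_j=2^is_j$. Then $\sigma_j\to0$ and
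$$\limsup_j d_H(L_j(A\sigma_j),L)\lesssim1/A\qquad(A\gr1).$$
Thus a limit $K_*$ of $K_j/\sigma_j$ has recession cone $T$ and is different from $T$. Since $0\in K_*\subset\{h\gr0\}$, it is not a translate of $T$ either.

If $K_*$ has infinitely many exposed points, Lemma~\ref{lem:cap} shows that $\{h\ls A\sigma_j\}$ contributes an arbitrarily large multiple of $t\,\U_k(r(\sigma_j))$ for large fixed $A$. Otherwise, by Straszewicz's theorem, $K_*$ is a polyhedron with at least two vertices $w$. Let $\Phi_w$ be the number of flags at $w$. We claim that
\begin{equation}\label{eq:split}
\sum_w\Phi_w\gr\Phi+1.
\end{equation}
Indeed, the normal cones of $K_*$ subdivide the polar cone of $T$. For each flag of the polar cone we can choose, in order of increasing dimension, a flag of the subdivision whose members lie in the given faces and have the same dimensions. These flags are distinct, and none of them uses an interior wall of the subdivision. This proves \eqref{eq:split}.

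\smallskip
\noindent\textbf{Conclusion.} We prove by induction on $m$ that, for all cones and all sequences in dimension $k$,
\begin{equation}\label{eq:Am}
X_j\gr(\min\{\Phi,m\}-o(1))\,t\,\U_k(R).
\end{equation}
The case $m=1$ is Lemma~\ref{lem:cap}. Assume \eqref{eq:Am} for $m$. Only the case of a polyhedron $K_*$ needs attention. Apply \eqref{eq:Am} to $K_j/\sigma_j$ at each of its vertices. There are at least two, so by \eqref{eq:split} the region $\{h\ls A\sigma_j\}$ contributes at least
$$(\min\{\Phi,m\}+1-o(1))\,t\,\U_k(r(\sigma_j))$$
for large $A$. Comparing with \eqref{eq:deficit} at $s=A\sigma_j$, we obtain \eqref{eq:Am} for $m+1$.

Now take $m\gr\Phi$ in the last estimate. In every case in which $d_H(L_j(s_j),L)=\eps$, the deficit is covered with a surplus of at least $(1-o(1))\,t\,\U_k(r(s_j))$. This proves \eqref{eq:vertex} for $k\gr3$, and Lemma~\ref{lem:plane} gives it for $k=2$. Finally, if the uniform convergence in the proposition fails, we can choose $\eps$ so that $s_j\gr t^\beta$ along a subsequence. The surplus then has order $tR^{k-1}$, contrary to the assumption on $X_j$.
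\end{proof}

\section{Rigidity}\label{sec:rigid}

Let $P$ be a simple polytope of dimension $k$. We say that $(K_j,t_j)$ is \emph{tight at} $P$ if $K_j\to P$, $t=t_j\to0$ and
$$U_{K_j}(t)\ls(1+o(1))\,\Phi(P)\,t\,\U_k(R).$$
For each facet $F$, choose points $x_F\in\partial K_j$ converging to a point of $\relint F$. Choose affine functions $\ell_F\gr0$ on $K_j$, with unit gradient, that vanish at $x_F$. They converge to $h_F$. So the polytopes $P_j=\bigcap_F\{\ell_F\gr0\}$ converge to $P$ and eventually have its combinatorial type.

\begin{proposition}\label{prop:rigid}
If $(K_j,t_j)$ is tight at $P$, then $\rho:=\sup_{P_j\setminus K_j}\prod_F\ell_F\ls t^{1-o(1)}$.
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=1$ we have $P_j=K_j$. Let $k\gr2$, write $K=K_j$, fix $0<\delta<1/2$, and put $\sigma=t^{1-\delta}$.

\smallskip
\noindent\textbf{Consequences of tightness.} Shift each $h_v$ so that its minimum on $K$ is $0$. By \eqref{eq:section} and Lemma~\ref{lem:cap}, the section $\{h_v=s\}$ contributes at least $k!\,(t/s)\U_{k-1}(\log(cs^k/t))$ to $U_K(t)$, for $s$ below a fixed constant. Each vertex belongs to $k!$ flags, so these bounds already add up to $(1-o(1))\Phi(P)\,t\,\U_k(R)$. Omitting from each integral a range of $s$ of ratio $Ct^{-\eps}$ costs $O(\eps tR^{k-1})$. Hence, by Lemma~\ref{lem:cap}, the following holds for all sufficiently small $\eps>0$ and large $j$:
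\begin{equation}\label{eq:nocap}
\text{a cap on which every $h_v$ varies by a factor at most $Ct^{-\eps}$ has volume less than $\sigma$.}
\end{equation}
Fix such an $\eps$. We write $A\preceq B$ for $A\ls t^{-C\eps}B$, where $C$ depends only on $k$. Put $N_v=K\cap\{h_v\ls t^\eps\}$. By the last part of Proposition~\ref{prop:vertex}, the rescaled sections at heights $s\gr t^\eps$ converge to the simplex $L_v$, and $N_v$ has diameter $O(t^\eps)$. By \eqref{eq:nocap}, a cap that avoids all $N_v$ has volume less than $\sigma$.

The same count shows that there are heights $s_v\in[t^{\eps/4},t^{\eps/5}]$ and $s_v'\in[t^{\eps/2},t^{\eps/3}]$ at which the rescaled sections, with levels $t/s^k$, are tight at $L_v$. Let $S$ be either of these two sections of $K$, and let $s$ be its height. By induction, there are affine functions $\ell_{S,F}\gr0$ on $S$, one for each $F\ni v$, with unit gradient, such that $S$ contains all points of its hyperplane at which they are positive and have product at least $\sigma$.

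We shall use the following observation. Suppose that affine functions $\ell\gr0$ on $K$ converge to $h_F$. Suppose also that $\ell\ls m$ at a point of $N_v$, where $v\in F$, and at a point of $K$ converging to a point of $\relint F$. Then, for some $a\approx1$,
\begin{equation}\label{eq:obs}
|\ell-a\,\ell_{S,F}|\preceq m+\sigma\quad\text{on bounded parts of the hyperplane of }S.
\end{equation}
Indeed, the segment joining the two points meets $S$ at a point $z$ with $\ell(z)\ls m$. After rescaling, $z$ converges to a relative interior point of the facet of $L_v$ given by $F$. Let $a$ be the derivative of $\ell$ along $\nabla\ell_{S,F}$. The function $\ell-a\ell_{S,F}$ is constant in this direction and is at most $m$ at $z$. It is at least $-C\sigma/s^{k-1}$ on a disc of radius $cs$ around the projection of $z$ to the level set $\{\ell_{S,F}=C'\sigma/s^{k-1}\}$, since this disc lies in $S$. As the function is affine, \eqref{eq:obs} follows.

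\smallskip
\noindent\textbf{The facets are flat.} Fix a facet $F$ and a convex body $B\subset\relint F$. Over $B$, the boundary of $K$ is the graph $x_k=\psi(y)$ of a convex function, where $x_k=h_F$. Let $\mathcal L$ be the set of functions $x_k-\varphi(y)$, with $\varphi$ an affine support of $\psi$ at a point of $B$. This set is connected. Let $\Delta$ be its diameter.

For $\ell\in\mathcal L$, let $m$ be its minimum over $\bigcup_vN_v$. The minimum is attained in some $N_v$ with $v\in F$. The cap $\{\ell\ls m/2\}$ has volume at least $cm\min\{1,m/\Delta\}^{k-1}$, so \eqref{eq:nocap} gives $m\lesssim\sigma+\sigma^{1/k}\Delta^{1-1/k}$. By \eqref{eq:obs}, $|\ell|\preceq m+\sigma$ on bounded parts of the two flats $\{\ell_{S,F}=0\}$ at $v$. These flats have dimension $k-2$, and near $v$ their projections to the hyperplane of $F$ are at distance $\approx s_v$. Therefore two elements of $\mathcal L$ associated with the same $v$ differ by $\preceq\sigma+\sigma^{1/k}\Delta^{1-1/k}$. There are boundedly many vertices and $\mathcal L$ is connected, so $\Delta$ obeys the same bound. Hence $\Delta\preceq\sigma$. If $B$ contains a neighborhood of $\lim x_F$, it follows that $\ell_F\preceq\sigma$ on the graph over $B$.

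Now let $v\in F$ and $m=\min_{N_v}\ell_F$. Take an affine $g$ with $0<g(v)<1$ that is negative at the other vertices, and choose $B$ to contain a ball on which $g>0$. If $m>0$, the cap $\{\ell_F\ls mg\}$ avoids all the sets $N_{v'}$ and has volume at least $cm-t^{-C\eps}\sigma$. So $m\preceq\sigma$. This holds for every $F\ni v$, so $N_v$ is within $O(t^\eps)$ of the corresponding vertex of $P_j$. Applying \eqref{eq:obs} to each $\ell_F$, we also get
\begin{equation}\label{eq:goodsection}
\prod_{F\ni v}\ell_F(x)\preceq\sigma\quad\text{for all }x\in P_j\setminus K\text{ with }h_v(x)=s_v.
\end{equation}

\smallskip
\noindent\textbf{The largest missing cap.} Assume that $\rho>0$, and let it be attained at a point $p$ in the closure of $P_j\setminus K$. The smooth convex set $P_j\cap\{\prod\ell_F\gr\rho\}$ lies in $K$, and $p$ belongs to the boundary of both. Hence, if $f$ is the number of facets,
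$$\Lambda(x):=\sum_F\ell_F(x)/\ell_F(p)\gr f\quad\text{on }K.$$
Along a subsequence $p$ converges to a point of $\partial P$. Move $p$ by $o(1)$ so that one of the small $\ell_F$ becomes zero and the other small ones are unchanged. This decreases $\Lambda$ by $1-o(1)$. So $\Lambda\ls f-1/2$ at the vertex of $P_j$ corresponding to some $v$. In particular $\ell_F(p)\gtrsim1$ for $F\not\ni v$. Use the functions $\ell_F$, $F\ni v$, as coordinates $x_i$, ordered so that $p_1\gr\dots\gr p_k$, and put $y_i=x_i/p_i$. Then $\prod p_i\approx\rho$, and there are constants $c_1,C_1$ such that
$$K\subset\Big\{\sum y_i\gr c_1\Big\},\qquad K\supset\Big\{y_i>0,\ \prod y_i\gr C_1,\ |x|\ls c_1\Big\}.$$

Suppose that $p_1\gr As_v$, where $A$ is a large constant. Consider the point with $h_v=s_v$ and $x_i=\min\{p_i,s_v\}/A$ for $i\gr2$. It has $x_1\approx s_v$ and $\sum y_i<c_1$. By \eqref{eq:goodsection} we get $s_v^k\rho\preceq\sigma$, that is, $\rho\preceq\sigma$.

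Otherwise $p_1\to0$. For a large constant $M$, consider the cap $K\cap\{y_1/M+\sum_{i\gr2}y_i\ls c_1/2\}$. It contains a box of volume $\approx\rho$, and $c_1/2\ls y_1\ls Mc_1/2$ on it. Put $h=Mx_1+\sum_{i\gr2}x_i$. The point $y=(c_1/4,4C_1/c_1,1,\dots,1)$ lies in $K$, so $\min_Kh\ls(Mc_1/4+C)p_1$. Thus $h-\min_Kh\approx p_1$ on the cap. The same is true if $h$ is replaced by its limit, since all points involved are within $O(p_1)$ of each other. Statement \eqref{eq:nocap} holds for every choice of $h_v$. Applying it with a multiple of this limit, we get $\rho\lesssim\sigma$.

In both cases $\rho\ls t^{1-\delta-C\eps}$, and $\delta,\eps$ are arbitrarily small.
\end{proof}

\section{Comparison with the cube}\label{sec:cube}

\begin{proposition}\label{prop:local}
There exist $\delta\in(0,1/4)$ and $t_1>0$, depending only on $n$, with the following property. Let $0<t\ls t_1$, and let $K\subseteq Q$ be a convex body that meets every facet of $Q$ within distance $1/4$ of its center. If $\rho:=\sup_{Q\setminus K}\Pi\ls t^{1-\delta}$, then
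$$W_K(t)\gr W_Q(t)+t^{2\delta}|Q\setminus K|.$$
\end{proposition}

In this section $\gamma=1/(4n)$ and $\delta\ls\gamma/20$. Implicit constants do not depend on $\delta$, and $t$ is small in terms of $\delta$. Put $E=Q\setminus K$ and $m=2+\rho/t$. We have $\rho\lesssim|E|$, because at least half of any box centered at a point of $E$ lies outside $K$. Since
\begin{equation}\label{eq:loss}
W_K(t)-W_Q(t)=|\{D_K\ls t<D_Q\}|-|E|,
\end{equation}
we want to move $E$ into the first set on the right. We do so along lines normal to the facets. Changing from one facet to another causes a loss, and we shall show that the bending of $\partial K$ compensates for it.

\subsection{Lines normal to a facet}

Fix a facet $F$ and write $x=(y,s)$, where $y\in F$ and $s$ is the distance from $F$. We have $D_{F\times[0,\infty)}(y,s)=g(y)s$ with $g(y)\approx\Pi(y)$, and this equals $D_Q(y,s)$ for $s\ls s_0$. Consider the subsets $Z\subset Y^*\subset Y$ of $F$ given by
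$$Y=\{\Pi\gr t^{1-\gamma/2}\},\qquad Y^*=\{\Pi\gr t^{1-2\gamma}\},\qquad Z=\{\Pi\gr t^{1-3\gamma},\ \min_i\bar y_i\ls t^{\gamma/2}\}.$$
Define
$$a(y)=t/g(y),\qquad\psi(y)=\inf\{s:(y,s)\in K\},\qquad b(y)=\inf\{s:D_K(y,s)>t\},\qquad\Gamma=b-a-\psi.$$
The function $\psi$ is convex. Since $K\supset\{\Pi>\rho\}$, we have $D_K\gtrsim\Pi$ where $\Pi>2^n\rho$. Hence, on $Y$,
\begin{equation}\label{eq:size}
0\ls\psi\ls\rho/\Pi,\qquad b\lesssim ma\lesssim t^{\gamma/4},\qquad D_K(y,1/2)>t.
\end{equation}
By convexity, $D_K(y,s)>t$ for $b<s\ls1/2$, and $D_Q(y,s)>t$ for $a<s\ls1/2$.

\begin{lemma}\label{lem:shift}
There is $\theta\in(0,1)$ such that the following holds for $y\in Y$, with $N(y)=F\cap((1+\theta)y-\theta F)$. Let $\varphi$ be an affine support of $\psi$ at $y$, and let $|y_i^*-y_i|\ls\theta\bar y_i/2$ for all $i$. Then
\begin{gather}
\Gamma(y)\gtrsim\min\{a(y),\,\psi(y^*)-\varphi(y^*)\}\gr0,\label{eq:bump}\\
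\big|E\cap(N(y)\times[0,a(y)/2])\big|\lesssim\Pi(y)\big(\min\{a(y),\psi(y)\}+\Gamma(y)\big).\label{eq:deep}
\end{gather}
\end{lemma}

\begin{proof}
Let $\ell(y',s')=\lambda(y')-\mu s'$ be nearly optimal for $F\times[0,\infty)$ at $(y,s)$. By Lemma~\ref{lem:box}, $\max_F\lambda\ls C\mu s$. For $y'\in N(y)$ and $s'\ls s/2$ we get
$$\ell(y',s')\gr(1+\theta)\lambda(y)-\theta\max_F\lambda-\mu s/2\gr1,$$
if $\theta\ls1/(2C)$. Let $\varphi\ls\psi$ be any affine function with $\varphi(y)\gr0$. The shear $s'\mapsto s'-\varphi(y')$ maps $K$ into $F\times[0,\infty)$. Let $V$ be the volume of the part of $N(y)\times[0,a/2]$ outside the image of $K$, so that $V\lesssim t$. For $s\gr a$ we obtain $D_K(y,\varphi(y)+s)\ls g(y)s-V$. Therefore
$$b(y)\gr\varphi(y)+a(y)+V/g(y).$$
If $\varphi$ supports $\psi$ at $y$, this gives $\Gamma\gr V/g$. The convex function $\psi-\varphi$ is at least its value at $y^*$ on half of the box $\{|y_i'-y_i^*|\ls\theta\bar y_i/2\}\subset N(y)$, and \eqref{eq:bump} follows. Taking $\varphi=0$ gives $V/g\ls\psi+\Gamma$. Together with $V/g\lesssim a$, this is \eqref{eq:deep}.
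\end{proof}

\subsection{Hardy inequalities}

Summing over all facets, define
$$G=\sum_F\int_{Y^*}\Gamma\,dy,\qquad H=\sum_F\int_Za\log(1+\psi/a)\,dy.$$
Let $E'$ be the set of $x\in E$ for which at least two $\bar x_i$ are at most $t^\gamma$.

\begin{lemma}\label{lem:hardy}
We have $H\lesssim G\log m+\rho t^{\gamma/5}$ and $|E\setminus E'|\lesssim mG$.
\end{lemma}

\begin{proof}
Fix $q>1$ with $4(q^3-1)\ls\theta/2$. Consider an affinely parametrized segment $y(u)$ in $Y^*$, with $u>0$, such that $u|dy_i/du|\ls4\bar y_i(u)$ for all $i$. Put $f(u)=\psi(y(u))$ and $\mu(v)=v(f'(qv)-f'(v))$, using right derivatives. By convexity and \eqref{eq:size}, the quantities $f(v)$, $v|f'(v)|$ and $\mu(v)$ are all $O(\rho/\Pi(y(v)))$. Summation by parts gives, for every $l\gr1$,
\begin{equation}\label{eq:parts}
f(u)\ls q\sum_{i<l}\mu(q^iu)+f(q^lu)+q^lu\max\{-f'(q^lu),0\}.
\end{equation}
A tangent at $u<v$ lies at least $(q-1)\mu(v)$ below $f$ at $q^2v$. So \eqref{eq:bump} gives
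\begin{equation}\label{eq:smallgain}
\Gamma(y(u))\gtrsim\min\{a(y(v)),\mu(v)\}\qquad(v/q<u<v).
\end{equation}

For the first inequality take $u=y_1$, where $y_1$ is small, and fix the other coordinates. The other choices of a coordinate and of an endpoint are symmetric. Put $\tau=t/\prod_{i\gr2}\bar y_i$ and $\beta(v)=v\mu(v)/\tau$. Then $a\approx\tau/u$ and $\beta\lesssim m$. The region between $f$ and its chord over $[v/q,q^2v]$ is a cap of a planar section $S$ of $K$, and its area is at least $c\tau\beta(v)$. By \eqref{eq:section}, $D_K\ls t$ where $\pi_S\ls\tau/\kappa$. Hence Lemma~\ref{lem:cap} gives
$$\int_{v/q}^{q^2v}(a+\Gamma)\,du\gr c\tau\log(c\beta(v)).$$
Use this when $\beta(v)$ is large, and \eqref{eq:smallgain} otherwise. In both cases
\begin{equation}\label{eq:loggain}
\int_{v/q}^{q^2v}\Gamma\,du\gtrsim\tau\log(1+\beta(v)).
\end{equation}
For $y(u)\in Z$ with $u\ls t^{\gamma/2}$, apply \eqref{eq:parts} with $q^l\approx t^{-\gamma/4}$. Since $\log(1+x)$ is subadditive,
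$$\log(1+\psi/a)\lesssim\sum_{i<l}\log\big(1+q^{-i}\beta(q^iu)\big)+t^{\gamma/4}\rho/t.$$
Integrate with respect to $\tau\,du/u$ and substitute $v=q^iu$. Then use
$$\sum_{i\gr0}\log(1+q^{-i}\beta)\lesssim\log(2+\beta)\log(1+\beta)$$
and \eqref{eq:loggain}. All points involved lie in $Y^*$. Integrating over the other coordinates and using $\int_Ya\lesssim tR^{n-1}$, we obtain the first inequality.

For the second, let $y_F\in K\cap F$ be within $1/4$ of the center of $F$. Take $y(u)=(1-u)y^0+uy_F$ with $y^0\in\partial F$. Then $\bar y_i(u)\gr u/4$, and $u\gr t^\gamma$ at the points with $\min_i\bar y_i>t^\gamma$. The function $f$ is non-increasing on $(0,1]$, with $f(1)=0$ and $f'(1)\gr0$. By \eqref{eq:parts}, $f(q^{-l})\ls q\sum_{i=1}^l\mu(q^{-i})$. Since $\mu\lesssim ma$, \eqref{eq:smallgain} gives
$$\int_{t^\gamma}^1f\,du\lesssim\sum_{i\gr1,\ q^{1-i}\gr t^\gamma}q^{-i}\mu(q^{-i})\lesssim m\int_{t^\gamma/q^2}^{1/q}\Gamma(y(u))\,du.$$
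The points in the last integral lie in $Y^*$. The Jacobian of $(y^0,u)\mapsto y(u)$ is bounded, and it is bounded below for $u\ls1/q$. So the integral of $\psi$ over $\{\min_i\bar y_i>t^\gamma\}$ is $O(mG)$. Every point of $E\setminus E'$ lies under this part of the graph of $\psi$ for its nearest facet.
\end{proof}

For $x\in E$ put $r(x)=\Pi(x)/t\ls m$, and define
$$A=\int_{E'}\min\{\log(1+1/r),R\}\,dx.$$

\begin{lemma}\label{lem:A}
We have $A\lesssim H+G$.
\end{lemma}

\begin{proof}
Write $x=(y',s')\in E'$ with respect to its nearest facet, and let $r_0$ be a small constant. If $r\gr r_0$, then $\Pi(y')\gr(r_0t)^{1-4\gamma}$, so $y'\in Z$. Moreover $s'\ls\psi(y')$, and the integrand is at most $C/(1+s'/a(y'))$. These points contribute $O(H)$.

Let $r<r_0$. By symmetry assume that $y'_1\ls y_i'\ls1/2$ for all $i$. Then $y_1'\ls t^\gamma$ and $s'\ls t^{4\gamma}$. Let $w\gr y_1'$ be minimal subject to
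$$p:=\prod_i\max\{y_i',w\}\gr2^nt^{1-3\gamma}.$$
Then $w\ls t^\gamma$. Either $w=y_1'$ or equality holds, so $ps'\lesssim t\max\{r,t^\gamma\}$. Put $M=c\min\{1/r,t^{-\gamma/2}\}$, and consider the points $y$ with
$$w\ls y_1\ls Mw,\qquad\frac{\max\{y_i',w\}}{1+\theta}\ls y_i\ls\max\{y_i',w\}\quad(i\gr2).$$
They belong to $Z$, and $y'\in N(y)$. Also $\Pi(y)\ls Mp$, so $s'\ls a(y)/2$ if $c$ is small. With respect to $dy/\Pi(y)$, these points have measure $\gtrsim\log M\gtrsim\min\{\log(1+1/r),R\}$, provided $r_0$ is small. By Fubini's theorem and \eqref{eq:deep}, the points with $r<r_0$ contribute at most
$$C\sum_F\int_Z(\min\{a,\psi\}+\Gamma)\,dy\lesssim H+G.\qedhere$$
\end{proof}

\subsection{Changing the facet}

\begin{proof}[Proof of Proposition~$\ref{prop:local}$]
For $x\in\operatorname{int}Q$ define
$$\beta_F(x)=\Big(\frac1R\log\frac1{\operatorname{dist}(x,F)}-\gamma\Big)_+,\qquad\chi_F=\frac{\beta_F}{\max\{1/2,\sum_{F'}\beta_{F'}\}}.$$
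Then $\sum_F\chi_F\ls1$, with equality where $\Pi\ls t^{3/4}$. If $y\in Y^*$ and $a\ls s\ls b$, then $s\ls t^{3\gamma/2}$ and $\Pi(y,s)\gtrsim t$, so $\chi_F(y,s)\gtrsim1$. For $y\in Y$ and $a<s<b$, the point $(y,s)$ satisfies $D_K\ls t<D_Q$. Splitting this interval at $a+\psi$, we get
$$|\{D_K\ls t<D_Q\}|\gr\sum_F\int_Y\int_a^b\chi_F\,ds\,dy\gr\int_E\omega\,dx+cG.$$
Here $\omega(x)$ is the sum of $\chi_F(y,s+a(y))$ over the facets for which $x=(y,s)$ has $y\in Y$ and $s\ls1/2$.

On $E\setminus E'$ we have $\omega\gr1$, because the term of the nearest facet equals $1$. Let $x\in E'$ with $r\gr t^{\gamma/2}$. Every facet with $\chi_F(x)>0$ has $s\ls t^\gamma$, and hence $y\in Y$. The shift by $a$ changes $\beta_F$ by at most $R^{-1}\log(1+C/r)$, and it leaves the other $\beta_{F'}$ unchanged. So $1-\omega\lesssim R^{-1}\log(1+1/r)$. If $r<t^{\gamma/2}$, we simply use $\omega\gr0$. Altogether $\int_E(1-\omega)\ls CA/R$. By \eqref{eq:loss} and Lemmas~\ref{lem:hardy} and~\ref{lem:A},
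$$W_K(t)-W_Q(t)\gr\Big(c-\frac{C\log m}R\Big)G-C\rho t^{\gamma/5}.$$
Since $\log m\ls2\delta R$, we can fix $\delta$ so that the coefficient of $G$ is at least $c/2$.

Finally $|E'|\lesssim mA$, so the same lemmas give $|E|\lesssim m(G\log m+\rho t^{\gamma/5})$. As $\rho\lesssim|E|$ and $m\lesssim t^{-\delta}$, the last term can be absorbed on the left. Thus $G\gtrsim t^\delta|E|/R$, and the proposition follows for small $t$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Wet parts}

\begin{proof}[Proof of Theorem~$\ref{th:wet}$]
Suppose that the theorem fails for $\alpha=0$ or for $\alpha=1$. Then there are symmetric bodies $K_j$ of volume one and levels $v=v_j\to0$ with
\begin{equation}\label{eq:contra}
w_{K_j}(v)<w_Q(v)+v\df(K_j).
\end{equation}
By John's theorem we may assume that $K_j$ converges to a symmetric convex body $P$ of volume one. By Lemma~\ref{lem:cube}, $w_{K_j}(v)\lesssim v\log^{n-1}(1/v)$. Lemma~\ref{lem:cap} then bounds the number of exposed points of $P$, so $P$ is a polytope.

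Compare Theorem~\ref{th:lsc} with Lemma~\ref{lem:cube}. The leading terms give $\Phi(P)\ls2^nn!$, so equality holds by Theorem~\ref{th:flags}. If $n=2$, this means that $P$ is a parallelogram. If $n\gr3$, the second terms give $\fs(P)\ls0$, and Theorem~\ref{th:flags} yields $\pv(P)\ls1=|P|$. In all cases $P$ is a parallelotope.

Since $U_{K_j}(v/\kappa)\ls W_{K_j}(v)$, the sequence $(K_j,v/\kappa)$ is tight at $P$. In Proposition~\ref{prop:rigid}, choose the points $x_F$ converging to the centers of the facets, and choose them and the functions $\ell_F$ symmetrically. Then $P_j$ is a parallelotope. Map it affinely onto $Q$, and let $K$ be the image of $K_j$. Put $d=|Q\setminus K|$ and $t=v(1-d)$, so that $\df(K_j)\ls d\to0$. For large $j$ the hypotheses of Proposition~\ref{prop:local} hold, and
$$w_{K_j}(v)=\frac{W_K(t)}{1-d}\gr W_Q(t)+t^{2\delta}d.$$
A point with $t<D_Q\ls v$ has, with respect to its nearest facet, $y\in Y$ and $t<g(y)s\ls v$. Hence $W_Q(v)-W_Q(t)\lesssim dvR^{n-1}$. It follows that $w_{K_j}(v)\gr w_Q(v)+vd$ for large $j$, which contradicts \eqref{eq:contra}.
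\end{proof}

\subsection{Random polytopes}

From now on $\alpha=1$. For $0<v<1$ put $M_v(K)=\{D_K\gr v|K|\}$. These sets are the zonoid trimmed regions of \cite{KM}, also known as Ulam floating bodies \cite{HSW}. The next identity combines the classical facet formula for $V_N$ with Dupin's formula for the curvature of the surface of buoyancy.

\begin{lemma}\label{lem:beta}
If $|K|=1$ and $N\gr n+1$, then
$$V_N(K)=(N-n)\binom Nn\int_0^1|M_v(K)|\,v^n(1-v)^{N-n-1}\,dv.$$
\end{lemma}

\begin{proof}
For $u\ne0$, let $s=s(u,v)$ be such that the cap $K\cap\{\langle u,x\rangle\gr s\}$ has volume $v$. The convex set
$$Z_v=\Big\{\int_K\phi(x)\,x\,dx:\ 0\ls\phi\ls1,\ \int_K\phi=v\Big\}$$
has support function $h(u,v)=sv+\int_K(\langle u,x\rangle-s)_+dx$. We have $Z_v=vM_v(K)$. Indeed, if $vx\in Z_v$ and $\ell(x)=1$, then $\int_K\ell_+\gr\int_K\phi\ell=v$. If $v\langle u,x\rangle>h(u,v)$, then the multiple $\ell$ of $\langle u,\cdot\rangle-s$ with $\ell(x)=1$ satisfies $\int_K\ell_+<v$.

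Let $|u|=1$, let $S=K\cap\{\langle u,x\rangle=s\}$, and let $z$ be the centroid of $S$. Implicit differentiation gives $\nabla_us=z$. Hence $\partial_vh=s$, the gradient $\nabla_uh$ is the integral of $x$ over the cap, and the Hessian of $h$ on $u^\perp$ is
$$I(u,v)=\int_S(x-z)\otimes(x-z)\,dx.$$
So the surface area measure of $Z_v$ has density $\det I$, and $\frac d{dv}|Z_v|=\int_{S^{n-1}}s\det I\,du$.

The volume of $P_N$ is the sum, over its facets, of $1/n$ times the area multiplied by the support number. The Blaschke--Petkantschin formula \cite[Theorem 7.2.7]{SW} therefore gives
$$V_N(K)=\binom Nn\frac{(n-1)!}n\int_{S^{n-1}}\int_\R s\,(1-v)^{N-n}\int_{S\times\dots\times S}|\conv(x_1,\dots,x_n)|^2\,dx\,ds\,du.$$
Expanding the squared determinant shows that the inner integral equals $\frac n{(n-1)!}|S|\det I$. Since $|dv|=|S|\,|ds|$,
$$V_N(K)=\binom Nn\int_0^1(1-v)^{N-n}\frac d{dv}|Z_v|\,dv.$$
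Integration by parts completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:random}$]
Put $d=\df(K)$, and apply an affine map so that $K\subseteq Q$ and $|K|=1-d$. We take the center of $Q$ as the origin. Set
$$\Delta(v)=|M_v(Q)|-|M_v(K)|/|K|.$$
By Lemma~\ref{lem:beta}, $V_N(Q)-V_N(K)=\E\Delta(B)$, where $B$ has the beta distribution with parameters $n+1$ and $N-n$. For all but countably many $v$ we have $\Delta(v)=w_K(v)-w_Q(v)$. So Theorem~\ref{th:wet} gives $\Delta(v)\gr vd$ for almost every $v\ls t_0$.

For every $v$ we have $\Delta(v)\gr-Cd$. This is trivial if $d\gr1/2$. Otherwise it follows from the inclusions
$$M_v(K)\subseteq M_{v(1-d)}(Q)\subseteq(1-d)^{-1}\big(M_v(Q)+dQ\big).$$
The first holds because $D_K\ls D_Q$, and the second follows from $\partial_vh=s$. Consequently,
$$V_N(Q)-V_N(K)\gr d\Big(\frac{n+1}{N+1}-C\,\mathbb P(B>t_0)\Big).$$
The probability decays exponentially in $N$, so the right side is at least $d/N$ for $N\gr N_0(n)$.
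\end{proof}

\bigskip

\noindent\textbf{2020 Mathematics Subject Classification.} Primary 52A22, 52A40; Secondary 60D05, 52B05, 32U25.

\smallskip

\noindent\textbf{Keywords.} Random polytopes, Sylvester's problem, wet part, half-space depth, zonoid depth, flags of polytopes, Lelong numbers.

\end{document}
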